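\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\F}{\mathbb{F}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\e}{\varepsilon}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\tp}{\widehat{\otimes}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title[Two-query codes of polynomial length]{Two-query locally decodable codes of polynomial length with short symbols}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for every $\e>0$ a message of length $m$ can be encoded by polynomially many symbols of $O(m^\e)$ bits each, so that any entry of the message is recovered by reading two symbols, each at a uniformly distributed position. This gives two-server private information retrieval with perfect privacy, logarithmic queries, polynomial storage and server time $O(m^\e)$. The best exponent known before was $\frac12+\e$. We also shorten the known binary codes with a large constant number of queries, and deduce lower bounds on the cotype constants of projective tensor products.
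\end{abstract}

\maketitle

\section{Introduction}

In what follows $[n]=\{1,\ldots,n\}$, and logarithms are natural unless a base is shown. The letters $C,c$ stand for positive universal constants that may change from line to line. The notation $A\lesssim B$ means $A\le CB$.

Locally decodable codes were introduced by Katz and Trevisan~\cite{KT00}. Our codes satisfy the following strong form of their definition.

\begin{definition}[smooth code]\label{def:code}
Let $\Sigma_0,\Sigma$ be finite sets. A map $\mathcal{C}:\Sigma_0^m\to\Sigma^n$ is a $k$-query code of smoothness $K$ if for every $x\in[m]$ there is a distribution over tuples $(i_1,\ldots,i_k,\Psi)$, where $i_1,\ldots,i_k\in[n]$ and $\Psi:\Sigma^k\to\Sigma_0$, such that with probability one
$$
\forall\, f\in\Sigma_0^m,\qquad \Psi\big(\mathcal{C}(f)_{i_1},\ldots,\mathcal{C}(f)_{i_k}\big)=f(x),
$$
and each $i_j$ takes each value with probability at most $K/n$. The code is perfectly smooth if $K=1$. It is linear if $\Sigma_0$ is a field, $\Sigma$ is a vector space over it, and $\mathcal{C}$ and the maps $\Psi$ are linear.
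\end{definition}

If $\phi n$ symbols of such a codeword are corrupted, then the decoder errs with probability at most $kK\phi$. The central problem of the subject is to decide when a constant number of queries is compatible with a length $n$ that is polynomial in $m$. It motivated the work of Bri\"et, Naor and Regev~\cite{BNR12} on tensor norms, to which we return in Section~\ref{sec:more}.

For a binary alphabet, two queries force $n\ge e^{cm}$~\cite{KdW04}, and three queries force $n\ge m^{3-o(1)}$~\cite{AGKM23}. Yekhanin~\cite{Yek08} and Efremenko~\cite{Efr09} found three-query codes of subexponential length. Very recently Ball, Podolskii and Prior~\cite{BPP26} obtained binary three-query locally decodable codes with
\begin{equation}\label{eq:bpp}
\log\log n\lesssim(\log\log m)^2 .
\end{equation}

With two queries, then, the symbols have to grow, and one asks how short they can be. This is the problem of two-server private information retrieval~\cite{CGKS98}: each server holds the codeword, receives a position, and returns a symbol. Dvir and Gopi~\cite{DG16} obtained symbols of $m^{o(1)}$ bits, and~\cite{BPP26} obtained $\exp(C(\log\log m)^2)$ bits. Both codes have superpolynomial length, so the servers cannot store their answers in polynomial space.

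At polynomial length, Beimel, Ishai and Malkin~\cite{BIM04} achieved symbols of $m^{1/2+\e}$ bits for every $\e>0$; see also~\cite{BIK05}. As far as we know the exponent $1/2$ has not been improved since. Henzinger and Ragavan~\cite{HR25,HR26} treat nearly linear storage, where their two-server exponent is above $0.8$. Applebaum and Shechter~\cite{AS26} reach every positive exponent with polynomial storage, but they assume the hardness of learning parity with noise, and only one of their two servers is confined to reading from a table.

We show that every positive exponent can be attained unconditionally.

\begin{theorem}\label{thm:main}
For every $\e\in(0,1/2]$ there is a prime $p\le e^{C\log^2(1/\e)}$ with the following property. Whenever $\e\log m\ge C\log^3(1/\e)$, there is a perfectly smooth linear two-query code $\F_p^m\to(\F_p^w)^n$ with
\begin{equation}\label{eq:main}
w\le m^\e\qquad\text{and}\qquad \log n\le e^{C\log^2(1/\e)}\log m .
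\end{equation}
\end{theorem}

For fixed $\e$ the length is polynomial. One may also let $\e$ depend on $m$. For example, $\e=1/\log\log m$ gives symbols of $m^{o(1)}$ bits with $\log n=(\log m)^{1+o(1)}$.

\begin{corollary}\label{cor:pir}
For every fixed $\e>0$ there is a one-round two-server protocol for private information retrieval from $m$ bits, with perfect correctness and perfect privacy, in which each server stores a table of polynomial size, receives $O_\e(\log m)$ bits, and returns one block of $O_\e(m^\e)$ bits of its table. The tables are computed in expected polynomial time, and the client runs in time $m^{\e+o(1)}$.
\end{corollary}

The qualitative content of Theorem~\ref{thm:main} has a second, independent proof. It is very short and works over every finite field.

\begin{theorem}\label{thm:plant}
Fix $\e\in(0,1/2]$. For all sufficiently large $m$ and every finite field $\F$ there is a linear two-query code $\F^m\to(\F^w)^n$ of smoothness $2$ with $w\le m^\e$ and $\log n\le(1/\e)^{C/\e}\log m$.
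\end{theorem}

In both proofs the message is a function on the discrete cube. One query returns its value up to an error, and the other returns a low degree polynomial that describes the error. This form of decoding comes from~\cite{BPP26}. For Theorem~\ref{thm:plant} we plant the desired index in a random array and sum the message over all the places where it might have been planted. The error has low degree for the reason that underlies the Nisan--Wigderson generator~\cite{NW94}.

For Theorem~\ref{thm:main} we follow~\cite{BPP26} in lowering the degree in stages by means of masked products, and we use one of their lemmas. In~\cite{BPP26} every coordinate of the cube is multiplied by all the hidden randomness, so already the first stage gives superpolynomial length. Our new step is to encode the randomness by an error correcting code and to give each coordinate only a few symbols. Error correction then cancels the terms of high degree, and for fixed $\e$ a stage multiplies $\log n$ by a constant.

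\subsection{More queries, binary codes and cotype}\label{sec:more}

It is asked in~\cite[Section~1.4]{BPP26} whether additional queries can improve~\eqref{eq:bpp}. The next theorem shows that the constant in~\eqref{eq:bpp} can be made arbitrarily small with a constant number of queries.

\begin{theorem}\label{thm:more}
For every $k\ge4$ and all sufficiently large $m$ there are a prime $p$ and a perfectly smooth linear $k$-query code $\F_p^m\to\F_p^n$ with
$$
\log\log n\lesssim\frac{(\log\log m)^2}{k}.
$$
For every $k\ge20$ and all sufficiently large $m$ there is a perfectly smooth $k$-query code $\{0,1\}^m\to\{0,1\}^n$ with
$$
\log\log n\lesssim\frac{\log k}{k}(\log\log m)^2 .
$$
\end{theorem}

We do not improve~\eqref{eq:bpp} for three queries, and we do not decide whether binary codes with a constant number of queries can have polynomial length.

For a real Banach space $X$ and $q\in[2,\infty)$, let $C_q(X)$ be the least constant such that all finite sequences $(x_i)$ in $X$ satisfy
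$$
\Big(\sum_i\|x_i\|^q\Big)^{1/q}\le C_q(X)\Big(\E\Big\|\sum_i\delta_ix_i\Big\|^2\Big)^{1/2},
$$
where the $\delta_i$ are independent uniform signs. The discovery of~\cite{BNR12} is that short codes make these constants large for projective tensor products. Their argument, applied to our codes, gives the following.

\begin{corollary}\label{cor:cotype}
Let $k\ge4$, and let $p_1,\ldots,p_k\in(1,\infty)$ satisfy $\sum_j1/p_j\le1$. If $n$ is large enough in terms of $k$, then for all $q\in[2,\infty)$,
$$
C_q\big(\ell_{p_1}^n\tp\cdots\tp\ell_{p_k}^n\big)\gtrsim\frac{1}{k2^k\log n}\exp\Big(\frac1q\,e^{c\sqrt{k\log\log n}}\Big).
$$
\end{corollary}

The new feature is the factor $k$ under the square root. Without it the bound follows from~\cite{BNR12} and~\eqref{eq:bpp}.

\section{Preliminaries}

Let $\F$ be a field. For real $s\in(0,d]$, let $\PP_s$ be the span of the functions $\{-1,1\}^d\to\F$ that depend on at most $s$ coordinates. Its elements are said to have degree at most $s$. We have
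\begin{equation}\label{eq:dim}
\dim\PP_s=\sum_{j\le s}\binom dj\le(ed/s)^s .
\end{equation}
In odd characteristic the Walsh functions $W_S(u)=\prod_{i\in S}u_i$ with $|S|\le s$ form a basis of $\PP_s$. Sign vectors are multiplied coordinatewise.

We put $d=\lceil\log_2m\rceil$ and, after padding with zeros, regard a message as a function $f:\{-1,1\}^d\to\F$. By~\eqref{eq:dim}, for $\e\in(0,1/2]$,
\begin{equation}\label{eq:g}
g=\frac{32}{\e}\log\frac1\e\qquad\Longrightarrow\qquad\dim\PP_{d/g}\le2^{\e d/2}\le m^\e .
\end{equation}

Our codewords will consist of $k$ tables indexed by the same set $\Omega$, and the decoder will read one entry of each table. Suppose that each of these entries has density at most $K$ with respect to the uniform measure on $\Omega$. Listing the queries in a random order then gives smoothness $K$, with $n=k|\Omega|$.

We will use Pisier's estimate for the Rademacher projection~\cite{Pis80}. If $X$ is a finite dimensional normed space, $Z:\{-1,1\}^m\to X$, and $Z_x=\E[\delta_xZ(\delta)]$, then
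\begin{equation}\label{eq:pisier}
\Big(\E\Big\|\sum_{x=1}^m\delta_xZ_x\Big\|^2\Big)^{1/2}\lesssim\log(1+\dim X)\max_\delta\|Z(\delta)\| .
\end{equation}

The following lemma and its proof are due to Ball, Podolskii and Prior~\cite{BPP26}, who adapt a construction of Sherstov~\cite{She13}. We need it on blocks of fixed size, with a prime that does not depend on $d$, so we give the argument in full.

\begin{lemma}[\cite{BPP26}]\label{lem:block}
For every $\ell_0\in\N$ there is an odd prime $p\le2^{C\ell_0}$ such that the following holds for every $\ell\in[\ell_0]$. Let $t=40\ell$, $b\le2^\ell$ and $\psi:\{0,1\}^b\to\F_p$. Then there is $A:\{-1,1\}^t\times(\F_p^b)^t\to\F_p$ such that for all $\gamma\in\{0,1\}^b$ and $\beta_1,\ldots,\beta_t\in\F_p^b$ the function
$$
u\longmapsto A\big(u,(\beta_i+u_i\gamma)_{i=1}^t\big)-W_{[t]}(u)\psi(\gamma)
$$
has degree at most $t-\ell$.
\end{lemma}

When this conclusion holds we say that $p$ is \emph{suitable} for $\ell$.

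\begin{proof}
Put $a=20\ell$, $D=2^{\ell+1}$ and $M=2D$. We first choose $p$ and construct a linear form $z(u)=\sum_i\theta_iu_i$ and weights $\mu:\{-1,1\}^t\to\F_p$ such that
\begin{equation}\label{eq:mu}
\begin{gathered}
\sum_u\mu(u)z(u)^D=1,\\
\sum_u\mu(u)z(u)^jW_S(u)=0\quad\text{if }0\le j<D-\ell\text{ and }|S|\le\ell.
\end{gathered}
\end{equation}

Choose $\theta_0,\ldots,\theta_a\in\{0,\ldots,M-1\}$ independently and uniformly. For $0\le r<M$ let
$$
U_r=\Big\{X\in\{0,1\}^a:\ \theta_0+\sum_{i=1}^a\theta_iX_i\equiv r\pmod M\Big\}.
$$
Let $H_r$ be the integer Gram matrix, for counting measure on $U_r$, of the characters $(-1)^{\sum_{i\in S}X_i}$ with $|S|\le\ell$. Its order $N$ is at most $2^{6\ell}$. For fixed $r$ the events $\{X\in U_r\}$ are pairwise independent and have probability $1/M$. Hence $M2^{-a}H_r$ has mean $I$, its entries have variance at most $M2^{-a}$, and
$$
\E\sum_r\big\|M2^{-a}H_r-I\big\|_{\mathrm{HS}}^2\le M^2N^22^{-a}\le2^{4-6\ell}<1 .
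$$
Fix a choice for which every $H_r$ is nonsingular. Changing $\theta_0$ only permutes the sets $U_r$, so we may take $\theta_0=0$. Since $1\le\det H_r\le2^{aN}$, these determinants have at most $2^{C\ell_0}$ prime divisors in total, over all $r$ and all $\ell\le\ell_0$. There is therefore a prime $p$ with $2^{\ell_0+6}<p\le2^{C\ell_0}$ that divides none of them. Note that $p>\max\{a,M\}$. From now on we work over $\F_p$.

The characters above are linearly independent on $U_r$. Thus there are weights $\nu_r$ on $U_r$ with $\sum_X\nu_r(X)Q(X)=Q(0)$ for every polynomial $Q$ of degree at most $\ell$. For $X\in U_r$ the integer $j_r(X)=(\sum_i\theta_iX_i-r)/M$ lies in $\{0,\ldots,a\}$. For a function $Q$ on $\{0,1\}^a\times\{0,1\}^a$ define
$$
\Lambda_r(Q)=\sum_{X\in U_r}\nu_r(X)\binom{a}{j_r(X)}^{-1}\sum_{|Y|=j_r(X)}Q(X,Y).
$$
The average of $\prod_{i\in T}Y_i$ over the strings of weight $j$ is $\binom{j}{|T|}/\binom{a}{|T|}$, and $j_r(X)$ is affine in $(X,r)$. So if $\deg Q\le\ell$ then the average over $Y$ is a polynomial of degree at most $\ell$ in $(X,r)$, and $\Lambda_r(Q)$ is a polynomial of degree at most $\ell$ in $r$. Also $\Lambda_r(1)=1$.

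Identify $(X,Y)$ with $u=(1,\ldots,1)-2(X,Y)$, and put $\theta_i=-M$ for $a<i\le t$. On the support of $\Lambda_r$ we have $z=z(1,\ldots,1)-2r$. Let $\mu$ be the weights of the functional
$$
\frac{1}{(-2)^DD!}\sum_{r=0}^D(-1)^{D-r}\binom Dr\Lambda_r .
$$
A finite difference of order $D$ annihilates polynomials of degree less than $D$ and sends $r^D$ to $D!$. This proves~\eqref{eq:mu}.

Next we find a polynomial $P$ of degree at most $b+2\ell\le D$ such that $P-\psi(\gamma)$ vanishes to order at least $\ell+1$ at every $\gamma\in\{0,1\}^b$. By linearity we may assume that $\psi(y)=\prod_{i\in T}y_i$. Let $\iota$ be the univariate polynomial of degree at most $2\ell+1$ that is $0$ modulo $y^{\ell+1}$ and $1$ modulo $(y-1)^{\ell+1}$. Write $\iota(y)=\sum_{j=0}^\ell L_j(y)(y^2-y)^j$ with each $L_j$ affine. Expand $\prod_{i\in T}\iota(y_i)$ and delete the terms with more than $\ell$ factors of the form $y_i^2-y_i$. The deleted terms vanish to order at least $\ell+1$ on $\{0,1\}^b$, so what remains is the required $P$.

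The homogeneous polynomial $G(\zeta,y)=\zeta^DP(y/\zeta)$ therefore satisfies
$$
G(\zeta,\zeta\gamma+\eta)=\zeta^D\psi(\gamma)+\sum_{0\le j<D-\ell}\zeta^jG_j(\gamma,\eta)
$$
for $\gamma\in\{0,1\}^b$ and certain functions $G_j$. Define
$$
A(u,v)=W_{[t]}(u)\sum_{\sigma\in\{-1,1\}^t}\mu(\sigma u)\,G\Big(z(\sigma u),\sum_i\theta_i\sigma_iv_i\Big).
$$
When $v_i=\beta_i+u_i\gamma$, the second argument of $G$ is $z(\sigma u)\gamma+\eta_\sigma$, where $\eta_\sigma=\sum_i\theta_i\sigma_i\beta_i$ does not depend on $u$. By~\eqref{eq:mu} the leading term contributes $W_{[t]}(u)\psi(\gamma)$. The rest is a linear combination of the functions $W_{[t]}(u)(\mu z^j)(\sigma u)$ with $j<D-\ell$. By~\eqref{eq:mu} the Walsh expansion of $\mu z^j$ involves only sets of size greater than $\ell$, so these functions have degree less than $t-\ell$.
\end{proof}

\section{Codes of polynomial length}

We begin with the planting construction, which does not use Lemma~\ref{lem:block}.

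\begin{proof}[Proof of Theorem~\ref{thm:plant}]
Take $g$ from~\eqref{eq:g}, and put $s=d/g$ and $M=\lceil8^g\rceil$. At most $2^dM^{d-s}$ words of $[M]^d$ agree with a given word in more than $s$ coordinates. Since $M^s/2^d\ge4^d$, a greedy choice gives $\K\subseteq[M]^d$ with $|\K|=4^d$ whose distinct elements agree in at most $s$ coordinates.

Let $V=\{-1,1\}^{[d]\times[M]}$. Attach a sign vector $\sigma^\kappa\in\{-1,1\}^d$ to each $\kappa\in\K$, and define
$$
y_\kappa(v)=\big(\sigma_i^\kappa v_{i,\kappa_i}\big)_{i=1}^d,\qquad N(v,x)=\big|\{\kappa\in\K:\ y_\kappa(v)=x\}\big| .
$$
If the $\sigma^\kappa$ are independent and uniform, then for fixed $(v,x)$ the number $N(v,x)$ is binomial with mean $2^d$. It exceeds $2^{d+1}$ with probability at most $e^{-2^d/3}$. There are $2^{d(M+1)}$ pairs $(v,x)$, so for large $d$ we can fix the signs so that
\begin{equation}\label{eq:balanced}
\forall\,(v,x)\in V\times\{-1,1\}^d,\qquad N(v,x)\le2^{d+1}.
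\end{equation}

Let $v[\kappa,x]$ be the array obtained from $v$ by overwriting the entry $(i,\kappa_i)$ with $\sigma_i^\kappa x_i$, for each $i\in[d]$. Then $y_\kappa(v[\kappa,x])=x$. For a message $f$ put
$$
A_f(v)=\sum_{\kappa\in\K}f(y_\kappa(v)),\qquad
B_f(\kappa,v)(x)=-\sum_{\kappa'\in\K\setminus\{\kappa\}}f\big(y_{\kappa'}(v[\kappa,x])\big).
$$
Both are linear in $f$, and
\begin{equation}\label{eq:plant}
f(x)=A_f(v[\kappa,x])+B_f(\kappa,v)(x).
\end{equation}
The vector $y_{\kappa'}(v[\kappa,x])$ depends on $x_i$ only if $\kappa'_i=\kappa_i$. Hence $B_f(\kappa,v)\in\PP_s$, and by~\eqref{eq:g} it is described by at most $m^\e$ field elements.

The codeword consists of the tables $A_f$ and $B_f$, where $A_f$ is repeated $|\K|$ times so that the two have equal size. The decoder chooses $(\kappa,v)$ uniformly, reads $B_f(\kappa,v)$ and a uniformly random copy of $A_f(v[\kappa,x])$, and applies~\eqref{eq:plant}. The query to $B_f$ is uniform. For the other query, \eqref{eq:balanced} shows that every $v'\in V$ satisfies
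$$
\Pr\big[v[\kappa,x]=v'\big]=\frac{2^dN(v',x)}{4^d|V|}\le\frac2{|V|}.
$$
The length is $2\cdot4^d\cdot2^{dM}$, and $M\le(1/\e)^{C/\e}$.
\end{proof}

To obtain perfect smoothness and the bound~\eqref{eq:main} we use the following notion.

\begin{definition}\label{def:red}
A reduction from degree $s$ to degree $s'$ consists of a finite set $\Omega$ and permutations $\pi_x$ of $\Omega$, indexed by $x\in\{-1,1\}^d$, such that for every $f\in\PP_s$ there are $A_f:\Omega\to\F$ and $B_f:\Omega\to\PP_{s'}$ with
\begin{equation}\label{eq:red}
\forall\,(x,\omega)\in\{-1,1\}^d\times\Omega,\qquad f(x)=A_f(\pi_x\omega)+B_f(\omega)(x).
\end{equation}
Its size is $\log|\Omega|$.
\end{definition}

By choosing $A_f,B_f$ on a basis of $\PP_s$, we may and will take them to be linear in $f$.

Reductions will be built in stages. Let $\Gamma$ be a finite set, and let $F:\{-1,1\}^d\times\Gamma\to\F$ have degree at most $s$ in its first argument. A \emph{stage} uses a finite vector space $V$ and a map $\xi:\{-1,1\}^d\times\Gamma\to V$, neither of which depends on $F$, to write
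\begin{equation}\label{eq:stage}
F(u,\gamma)=A\big(u,\beta+\xi(u,\gamma)\big)+F'\big(u,(\gamma,\beta)\big)
\end{equation}
for all $u,\gamma$ and all $\beta\in V$. Here $F'$ has smaller degree in $u$. The next stage is applied to $F'$, with $\Gamma\times V$ in place of $\Gamma$.

We start from $\Gamma=\{-1,1\}^d$ and $F(u,\alpha)=f(u\alpha)$. After $J$ stages put $\Omega=\{-1,1\}^d\times V_1\times\cdots\times V_J$. For $\omega=(\alpha,\beta_1,\ldots,\beta_J)$ write $\gamma_j=(\alpha,\beta_1,\ldots,\beta_j)$, and define
\begin{equation}\label{eq:pi}
\pi_x\omega=\big(x\alpha,\ \beta_1+\xi_1(x\alpha,\gamma_0),\ \ldots,\ \beta_J+\xi_J(x\alpha,\gamma_{J-1})\big).
\end{equation}
This is a permutation, since $\alpha,\beta_1,\ldots,\beta_J$ can be recovered in turn. Now combine the identities~\eqref{eq:stage} at $u=x\alpha$. The sum of the $J$ terms $A$ is a function of $\pi_x\omega$. For fixed $\omega$, the last remainder has the same degree in $x$ as in $u$. Thus we obtain~\eqref{eq:red}.

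The next lemma is the main step. It allows different blocks of coordinates to carry different small pieces of information about $\gamma$.

\begin{lemma}\label{lem:correct}
Let $p$ be suitable for $\ell$, let $t=40\ell$, and let $b\le2^\ell$. Let $S_1,\ldots,S_r$ be disjoint $t$-element subsets of $S\subseteq[d]$. Suppose that $\psi:\Gamma\to\F_p$ and $E_1,\ldots,E_r:\Gamma\to\{0,1\}^b$ satisfy
\begin{equation}\label{eq:distance}
\big|\{j:\ E_j(\gamma)=E_j(\gamma')\}\big|\ge r/2\quad\Longrightarrow\quad\psi(\gamma)=\psi(\gamma').
\end{equation}
Then there is a function $A(u,v)$, where $v=(v_i)_{i\in S_1\cup\cdots\cup S_r}$ and $v_i\in\F_p^b$, with the following property. For every $\gamma\in\Gamma$ and all $\beta_i\in\F_p^b$, if
\begin{equation}\label{eq:subst}
v_i=\beta_i+u_iE_j(\gamma)\qquad(i\in S_j,\ j\in[r]),
\end{equation}
then $A(u,v)-W_S(u)\psi(\gamma)$ has degree at most $|S|-r\ell/4$ in $u$.
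\end{lemma}

\begin{proof}
For $j\in[r]$ and $\tau\in\{0,1\}^b$, apply Lemma~\ref{lem:block} on the block $S_j$ to the indicator of $\tau$. We get a function $A_{j,\tau}$ of $(u_i,v_i)_{i\in S_j}$ which under~\eqref{eq:subst} becomes
\begin{equation}\label{eq:local}
A_{j,\tau}=W_{S_j}\mathbf{1}_{\{E_j(\gamma)=\tau\}}+R_{j,\tau},\qquad\deg R_{j,\tau}\le t-\ell .
\end{equation}
Replace $A_{j,0}$ by $W_{S_j}-\sum_{\tau\ne0}A_{j,\tau}$. This preserves~\eqref{eq:local} and ensures that
\begin{equation}\label{eq:zero}
\sum_\tau R_{j,\tau}=0 .
\end{equation}

Define $\Delta(\tau_1,\ldots,\tau_r)=\psi(\gamma')$ if there is $\gamma'\in\Gamma$ such that $\tau_j\ne E_j(\gamma')$ for at most $r/4$ indices $j$, and $\Delta(\tau_1,\ldots,\tau_r)=0$ otherwise. This is well defined by~\eqref{eq:distance}. With $S_0=S\setminus\bigcup_{j=1}^rS_j$, put
$$
A=W_{S_0}\sum_{\tau_1,\ldots,\tau_r}\Delta(\tau_1,\ldots,\tau_r)\prod_{j=1}^rA_{j,\tau_j}.
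$$
Substitute~\eqref{eq:local} and expand. The contribution in which the remainders are taken exactly at the indices of $T\subseteq[r]$ is
\begin{equation}\label{eq:T}
W_{S_0}\prod_{j\in[r]\setminus T}W_{S_j}\sum_{(\tau_j)_{j\in T}}\Delta\big((\tau_j)_{j\in T},(E_j(\gamma))_{j\notin T}\big)\prod_{j\in T}R_{j,\tau_j}.
\end{equation}
For $T=\emptyset$ this is $W_S\psi(\gamma)$. If $0<|T|\le r/4$, then every value of $\Delta$ in~\eqref{eq:T} equals $\psi(\gamma)$, so the sum factorizes and vanishes by~\eqref{eq:zero}. If $|T|>r/4$, then~\eqref{eq:T} has degree at most $|S|-|T|\ell$.
\end{proof}

\begin{proposition}\label{prop:dense}
For every $g\ge2$ there is a prime $p\le e^{C\log^2g}$ such that for all $d\ge Cg\log^2g$ there is a reduction over $\F_p$ from degree $d$ to degree $d/g$ of size at most $e^{C\log^2g}d$.
\end{proposition}

\begin{proof}
Let $\ell=\lceil C_1\log^2g\rceil$, where $C_1$ is a large universal constant, and let $t=40\ell$. Choose $p\le2^{C\ell}$ suitable for $\ell$. By the assumption on $d$ we have $d/g\ge8t$.

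We describe a stage that starts from a degree bound $s\in[d/g,d]$. Suppose that the elements of $\Gamma$ are written as strings of $h$ bits, where $h\ge d$. Initially $h=d$. Put
$$
\lambda=\lceil8d/s\rceil\le9g,\qquad \kappa=\lceil s/(8t)\rceil,\qquad b=\lceil9tgh/d\rceil .
$$
Assume for the moment that $b\le2^\ell$. Partition $[d]$ into $\lceil d/(t\lambda)\rceil$ intervals of length at most $t\lambda$. Their number is at most $s/(8t)+1\le s/(4t)$. A \emph{label} is a pair $(I,a)$, where $I$ is one of these intervals and $a\in[\lambda]$. The number $L$ of labels is at most $18g\kappa$.

For each label choose independently a uniformly random linear map $E_{I,a}:\F_2^h\to\F_2^b$. The probability that some nonzero vector is annihilated by $\kappa$ of these maps is at most
\begin{equation}\label{eq:random code}
2^h\binom L\kappa2^{-b\kappa}\le\big(50g\cdot2^{h/\kappa-b}\big)^\kappa\le\big(50g\cdot2^{-tg}\big)^\kappa\le\frac12,
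\end{equation}
where we used $h/\kappa\le8tgh/d$ and $h\ge d$. So we can fix the maps in such a way that distinct elements of $\Gamma$ have the same image for fewer than $s/(8t)$ labels. Regard these images as vectors in $\{0,1\}^b\subseteq\F_p^b$. Writing $I(i)$ for the interval that contains $i$, define
$$
\xi(u,\gamma)=\big(u_iE_{I(i),a}(\gamma)\big)_{i\in[d],\,a\in[\lambda]}\in V=\F_p^{d\lambda b}.
$$

Expand $F(u,\gamma)=\sum_{|S|\le s}W_S(u)\psi_S(\gamma)$, and consider a set $S$ with $|S|>s/2$. Inside each interval split the elements of $S$ into blocks of size $t$, leaving fewer than $t$ unused. Fewer than $s/4$ elements are unused in total, so there are $r\ge s/(4t)$ blocks. An interval $I$ contains at most $\lambda$ blocks, and we give them distinct labels $(I,a)$. The maps attached to these $r$ labels satisfy~\eqref{eq:distance}, because $r/2\ge s/(8t)$ agreements force $\gamma=\gamma'$. The vectors~\eqref{eq:subst} are among the components of $\beta+\xi(u,\gamma)$. Hence Lemma~\ref{lem:correct} expresses $W_S\psi_S$ as a function of $(u,\beta+\xi(u,\gamma))$ plus a remainder of degree at most
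$$
s-\frac{r\ell}4\le s-\frac{s\ell}{16t}=\Big(1-\frac1{640}\Big)s .
$$
Sum over $S$, and put the terms with $|S|\le s/2$ into the remainder. This gives~\eqref{eq:stage} with the new degree bound $(1-1/640)s$.

After $J\le1+640\log g$ stages the degree is at most $d/g$. A stage replaces $h$ by
$$
h+d\lambda b\lceil\log_2p\rceil\le(C\ell g)^2h .
$$
Thus throughout the process both $h/d$ and $b$ are at most
$$
(C\ell g)^{2J+2}\le\exp\big(C\log C_1\cdot\log^2g\big),
$$
with $C$ independent of $C_1$. For large $C_1$ this is at most $2^\ell$. This justifies the assumption $b\le2^\ell$ and gives the bound on the size.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Proposition~\ref{prop:dense} with $g$ from~\eqref{eq:g}. Since $\log g\lesssim\log(1/\e)$, the hypothesis on $m$ gives $d\ge Cg\log^2g$. Encode $f$ by the two tables $A_f$ and $B_f$, padding the entries of $A_f$ with zeros. To recover $f(x)$, choose $\omega\in\Omega$ uniformly, read $A_f(\pi_x\omega)$ and $B_f(\omega)$, and use~\eqref{eq:red}. Both positions are uniform in $\Omega$. We have $n=2|\Omega|$ and $w=\dim\PP_{d/g}\le m^\e$.
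\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:pir}]
The first server stores $A_f$ and receives $\pi_x\omega$. The second stores $B_f$ and receives $\omega$. Only the running times remain to be checked. By~\eqref{eq:random code}, the maps $E_{I,a}$ are found in expected polynomial time by sampling them and testing all $2^h=m^{O_\e(1)}$ vectors. They do not depend on $f$ and are described by $O_\e(d^2)$ bits. The tables are then found by solving~\eqref{eq:red}, which is a linear system of polynomial size. The client computes~\eqref{eq:pi} in time polynomial in $d$, and evaluates at $x$ a Walsh expansion with at most $m^\e$ terms.
\end{proof}

\section{From degree reductions to binary codes and cotype}

For Theorem~\ref{thm:more} we need reductions that start from an intermediate degree. Here there is no need to economize, and we multiply every coordinate by every hidden bit, as in~\cite{BPP26}.

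\begin{lemma}\label{lem:sparse}
Let $s\le d$ and $g>1$. Suppose that $p$ is suitable for $\ell$, that $\ell\ge C\log^2(s\log p)$, and that $s/g\ge320\ell$. Then there is a reduction over $\F_p$ from degree $s$ to degree $s/g$ of size at most $(d\log p)^{C(1+\log g)}$.
\end{lemma}

\begin{proof}
Let $t=40\ell$. Write each sign as one bit and each field element as $\lceil\log_2p\rceil$ bits, so that $\gamma$ becomes a string in $\{0,1\}^h$. In every stage take $\xi(u,\gamma)=(u_i\gamma)_{i\in[d]}$.

We maintain the property that $F$ is a sum of terms $W_S(u)\psi(\gamma)$ in which $\psi$ depends on at most $b$ bits of $\gamma$. Initially this holds with $b=s$. Let $s'\ge s/g$ be the current degree bound, and consider a term with $|S|>s'/2$. Since $s'\ge8t$, the set $S$ contains $r\ge s'/(4t)$ disjoint blocks of size $t$. Let each of $E_1,\ldots,E_r$ be the restriction to the bits on which $\psi$ depends. If $b\le2^\ell$, then Lemma~\ref{lem:correct} leaves a remainder of degree at most $(1-1/640)s'$. Its Walsh coefficients depend only on those bits and on at most $sb$ entries of $\beta$.

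So a stage multiplies $b$ by at most $2s\lceil\log_2p\rceil$ and $h$ by at most $2d\lceil\log_2p\rceil$. There are at most $1+640\log g$ stages, and $g\le s$. Hence $\log b\lesssim\log^2(s\log p)$ throughout, which ensures $b\le2^\ell$, and the size is as stated.
\end{proof}

We now compose reductions, giving each its own table, in the spirit of Ambainis' recursion~\cite{Amb97}. The position read in a later table may contain all the earlier randomness unmasked. For this reason the sizes add.

\begin{proof}[Proof of Theorem~\ref{thm:more}]
Let $d$ be large in terms of $k$. Choose a prime $p$ with $\log p\lesssim(\log d)^3$ that is suitable for every $\ell\le(\log d)^3$. Let $s_0,\ldots,s_{k-3}$ be the geometric progression from $s_0=d$ to $s_{k-3}=(\log d)^3$, and let $s_{k-2}=(\log\log d)^3$.

For $j\in[k-2]$, Lemma~\ref{lem:sparse} applies with $s=s_{j-1}$, $g=s_{j-1}/s_j$ and $\ell=\lfloor s_j/320\rfloor$. Indeed, $\log^2(s_{j-1}\log p)$ is at most $C(\log d)^2$ for $j\le k-3$, and at most $C(\log\log d)^2$ for $j=k-2$. We obtain reductions $(\Omega_j,\pi^j,A^j,B^j)$ from degree $s_{j-1}$ to degree $s_j$, each of size at most $\exp(C(\log d)^2/k)$.

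Put $\Omega=\Omega_1\times\cdots\times\Omega_{k-2}\times\PP_{s_{k-2}}^*$, where the star denotes the dual space. Since $\dim\PP_{s_{k-2}}\le(d+1)^{s_{k-2}}$, for large $d$ we have
\begin{equation}\label{eq:size}
\log\log(k^2|\Omega|)\lesssim\frac{(\log\log m)^2}k .
\end{equation}
Given a message $f$ and $\omega=(\omega_1,\ldots,\omega_{k-2},\varphi)\in\Omega$, define $f_0=f$ and $f_j=B^j_{f_{j-1}}(\omega_j)\in\PP_{s_j}$. Note that $f_j$ depends only on $f$ and $\omega_1,\ldots,\omega_j$. The $k$ tables are
$$
a_j^f(\omega)=A^j_{f_{j-1}}(\omega_j)\quad(j\le k-2),\qquad a_{k-1}^f(\omega)=-a_k^f(\omega)=\varphi(f_{k-2}).
$$
They are linear in $f$. Define permutations $\Pi_{x,j}$ of $\Omega$ as follows. For $j\le k-2$, apply $\pi_x^j$ to the coordinate $\omega_j$. For $j=k-1$, add to $\varphi$ the functional of evaluation at $x$. For $j=k$, take the identity. The last two tables form the basic two-server scheme of~\cite{CGKS98}, and together they return $f_{k-2}(x)$. By~\eqref{eq:red}, $a_j^f(\Pi_{x,j}\omega)=f_{j-1}(x)-f_j(x)$ for $j\le k-2$. Hence
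\begin{equation}\label{eq:sum}
f(x)=\sum_{j=1}^ka_j^f(\Pi_{x,j}\omega)
\end{equation}
for all $x$ and $\omega$. Choosing $\omega$ uniformly proves the first assertion.

For a binary message, represent its bits by the field elements $0$ and $(p-1)/2$. Regard the table entries as integers in $\{0,\ldots,p-1\}$. Replace $a_j^f$ by $\lceil\log_2(8k)\rceil$ binary tables, which hold the leading binary digits of $a_j^f/p$. By~\eqref{eq:sum}, reading one bit from each new table determines $f(x)/p$ modulo $1$ up to an error of at most $1/8$. The two possible values are at distance at least $1/3$ modulo $1$, so $f(x)$ is determined. This uses $k\lceil\log_2(8k)\rceil$ queries. Given a budget of $k'\ge20$ queries, take the largest $k\ge4$ that fits and pad with dummy queries. Then $k\gtrsim k'/\log k'$, and the second assertion follows from~\eqref{eq:size}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cotype}]
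We adapt the argument of~\cite{BNR12} to~\eqref{eq:sum}. Take $m=\lceil\exp\exp(c\sqrt{k\log\log n})\rceil$, with $c$ so small that~\eqref{eq:size} gives $|\Omega|\le n$. Equip $\Omega$ with the uniform probability measure, and let
$$
X=L_{p_1}(\Omega)\tp\cdots\tp L_{p_k}(\Omega).
$$
Each factor is isometric to a $1$-complemented subspace of $\ell_{p_j}^n$, so it suffices to bound $C_q(X)$ from below. By H\"older's inequality,
$$
T_x(y_1\otimes\cdots\otimes y_k)=\E_\omega\prod_{j=1}^ky_j(\Pi_{x,j}\omega)
$$
defines a functional of norm at most one on $X$.

For $\delta\in\{-1,1\}^m$, let $f_\delta(x)=0$ if $\delta_x=1$ and $f_\delta(x)=(p-1)/2$ otherwise. Define
$$
Z(\delta)=\operatorname{Re}\bigotimes_{j=1}^k\exp\big(2\pi i\,a_j^{f_\delta}/p\big).
$$
This is a sum of at most $2^k$ elementary tensors of real functions bounded by one, so $\|Z(\delta)\|_X\le2^k$. By~\eqref{eq:sum}, $T_xZ(\delta)=\cos(2\pi f_\delta(x)/p)$. Consequently $Z_x=\E[\delta_xZ(\delta)]$ satisfies
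$$
\|Z_x\|_X\ge T_xZ_x=\frac{1+\cos(\pi/p)}2\ge\frac12 .
$$
The definition of $C_q(X)$ and~\eqref{eq:pisier} now give $m^{1/q}\lesssim C_q(X)\,k2^k\log n$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AGKM23}
O.~Alrabiah, V.~Guruswami, P.~K. Kothari, and P.~Manohar.
A near-cubic lower bound for 3-query locally decodable codes from semirandom CSP refutation.
In {\em Proc. 55th STOC}, pages 1438--1448, 2023.

\bibitem{Amb97}
A.~Ambainis.
Upper bound on the communication complexity of private information retrieval.
In {\em Proc. 24th ICALP}, pages 401--407, 1997.

\bibitem{AS26}
B.~Applebaum and S.~Shechter.
Retrieve-compute PIR and its applications.
ECCC report TR26-113, 2026.

\bibitem{BPP26}
M.~Ball, V.~Podolskii, and M.~Prior.
Quasipolynomial-size private simultaneous messages, improved PIR and LDC.
arXiv:2612.15483, 2026.

\bibitem{BIK05}
A.~Beimel, Y.~Ishai, and E.~Kushilevitz.
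General constructions for information-theoretic private information retrieval.
{\em J. Comput. System Sci.}, 71(2):213--247, 2005.

\bibitem{BIM04}
A.~Beimel, Y.~Ishai, and T.~Malkin.
Reducing the servers' computation in private information retrieval: PIR with preprocessing.
{\em J. Cryptology}, 17(2):125--151, 2004. Preliminary version in CRYPTO 2000.

\bibitem{BNR12}
J.~Bri\"et, A.~Naor, and O.~Regev.
Locally decodable codes and the failure of cotype for projective tensor products.
arXiv:1208.0539, 2012.

\bibitem{CGKS98}
B.~Chor, O.~Goldreich, E.~Kushilevitz, and M.~Sudan.
Private information retrieval.
{\em J. ACM}, 45(6):965--981, 1998.

\bibitem{DG16}
Z.~Dvir and S.~Gopi.
2-server PIR with subpolynomial communication.
{\em J. ACM}, 63(4):Art.~39, 2016.

\bibitem{Efr09}
K.~Efremenko.
3-query locally decodable codes of subexponential length.
In {\em Proc. 41st STOC}, pages 39--44, 2009.

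\bibitem{HR25}
A.~Henzinger and S.~Ragavan.
Two-server private information retrieval in sublinear time and quasilinear space.
In {\em Eurocrypt}, 2026. Cryptology ePrint Archive, paper 2025/2008.

\bibitem{HR26}
A.~Henzinger and S.~Ragavan.
Doubly-efficient private information retrieval from modular forms.
arXiv:2611.11859, 2026.

\bibitem{KT00}
J.~Katz and L.~Trevisan.
On the efficiency of local decoding procedures for error-correcting codes.
In {\em Proc. 32nd STOC}, pages 80--86, 2000.

\bibitem{KdW04}
I.~Kerenidis and R.~de~Wolf.
Exponential lower bound for 2-query locally decodable codes via a quantum argument.
{\em J. Comput. System Sci.}, 69(3):395--420, 2004.

\bibitem{NW94}
N.~Nisan and A.~Wigderson.
Hardness vs randomness.
{\em J. Comput. System Sci.}, 49(2):149--167, 1994.

\bibitem{Pis80}
G.~Pisier.
Un th\'eor\`eme sur les op\'erateurs lin\'eaires entre espaces de Banach qui se factorisent par un espace de Hilbert.
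{\em Ann. Sci. \'Ecole Norm. Sup. (4)}, 13(1):23--43, 1980.

\bibitem{She13}
A.~A. Sherstov.
Optimal bounds for sign-representing the intersection of two halfspaces by polynomials.
{\em Combinatorica}, 33(1):73--96, 2013.

\bibitem{Yek08}
S.~Yekhanin.
Towards 3-query locally decodable codes of subexponential length.
{\em J. ACM}, 55(1):Art.~1, 2008.

\end{thebibliography}
\end{document}
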